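\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\def\IR{\mathbb R}\def\IQ{\mathbb Q}\def\IN{\mathbb N}\def\IU{\mathbb U}
\def\an{\mathrm{an}}\def\Rae{\IR_{\an,\exp}}
\def\D{\mathcal D}\def\cO{\mathcal O}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\dcl{\operatorname{dcl}}
\newcommand{\hd}[1]{\par\vspace{0.3cm}{\bf #1}\par\nopagebreak}
\newcommand{\pf}{\par{\bf Proof:}\par\nopagebreak}
\newcommand{\eop}{\hfill$\Box$\par}
\newcommand{\eoc}{\hfill$\Box_{\mathrm{Claim}}$\par}

\begin{document}

\begin{center}
{\bf\Large Volumes and integrals in $\Rae$ and the Denjoy class}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small{\bf Abstract.}
We determine which functions occur, outside a definable set of smaller dimension, as parameterized integrals in the o-minimal structure $\Rae$. They are the smooth functions whose derivatives of order $k$ are locally bounded by $(Ck\log k)^k$. Every such integral satisfies these bounds off a nowhere dense definable set, and every function satisfying them is locally such an integral. This class is quasianalytic, so off their exceptional sets all these integrals are locally definable in a single o-minimal structure. We also exhibit a family of plane sets definable in $\IR_{\exp}$ whose area is nowhere analytic. Hence no o-minimal expansion of the real field with analytic cell decomposition is closed under integration.}

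\section*{Introduction}

O-minimal structures are closed under most operations of analysis, but in general not under integration. For globally subanalytic data the new functions are well understood. Lion and Rolin [20] and Comte, Lion and Rolin [3] proved that the volume of the members of a globally subanalytic family is a polynomial in globally subanalytic functions and their logarithms. Cluckers and D. Miller [2] showed that these polynomials form a class closed under integration. In particular, such volumes are piecewise analytic and definable in $\Rae$. Kaiser's Lebesgue theory on non-archimedean real closed fields [16] rests on this description, since it measures a set by evaluating a real volume function at non-standard parameters.

Much less is known when the data involve the exponential function. In 1997 van den Dries [6] asked whether the parameterized integrals of an o-minimal structure are definable in a larger one, and he singled out $\Rae$ as a case where no description was available. This structure is not closed under integration [8]. Antiderivatives of unary functions lie in its Pfaffian closure [24]. Special integrands have been treated by Kaiser [15] (powers with algebraic exponents), by Kaiser and Ruppert [17] (Gaussian kernels), and by Cluckers, Comte, Rolin and Servi [1] (power-constructible functions). The latter authors record that no o-minimal structure containing all parameterized integrals of $\Rae$ is known.

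We describe these integrals for arbitrary integrands and in all dimensions. Let $\D$ be the Denjoy class of smooth functions whose derivatives of order $k\geq2$ are locally bounded by $(Ck\log k)^k$. We prove the following (Theorems 4.4, 5.2 and 5.3).
\begin{itemize}
\item[(A)] {\it Let $U\subset\IR^q$ be open and let $f:U\times\IR^n\to\IR$ be definable in $\Rae$ and integrable for each value of the parameter. Then $F(t)=\int f(t,x)\,dx$ is of class $\D$ outside a closed definable set $Z$ of dimension less than $q$.}
\item[(B)] {\it Conversely, on every compact box in its domain, a function of class $\D$ is such an integral.}
\item[(C)] {\it The function
\[(\tau,b,c)\mapsto\int_0^\infty\frac{e^{-x}}{1-c\,\exp(-bx^\tau)}\,dx\]
is analytic at no point of $]0,1[^3$.}
\end{itemize}
The class $\D$ is quasianalytic, and by Rolin, Speissegger and Wilkie [22] it generates an o-minimal structure. So (A) answers the question of van den Dries for $\Rae$ affirmatively on compact subsets of $U\setminus Z$, with one structure for all integrands. By (B), any structure defining all these integrals must contain this one. By (C), even the areas of families definable in $\IR_{\exp}$ escape every structure with analytic cell decomposition. We do not control $F$ as the parameter approaches $Z$, the boundary of $U$, or infinity, so the global question for $\Rae$ is not settled here.

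The factor $\log k$ can be seen on the family $\exp(-x^t)$, $x>1$. As a function of a complex variable $t$ it is bounded where $|\im t|\log x<\pi/2$. For a derivative of order $k$ only those $x$ matter which are bounded by a power of $k$, and this leaves a strip of width about $1/\log k$. There are two obstacles to making a proof of this observation. The singularities of the integrand move with $t$. Moreover, nested exponentials cause further losses, and already a factor $(\log k)^2$ would destroy quasianalyticity. We overcome both by treating $N=\log k$ as an additional variable of the structure, on which the cells and the coordinates of integration may depend. The main step is to construct, by valuation theory, coordinates in which the integrand is built up without cancellation of large terms.

This construction uses the logarithmic scales of Lion and Rolin [19] and the method of adjoining exponentials from van den Dries, Macintyre and Marker [7]. Freni [13] gives a recent analysis of germs at a cut along such lines. Denjoy classes are known to arise from changes of logarithmic scale in another setting, namely \'Ecalle's theory of cohesive functions [12].

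Section 1 collects background and reduces (A) to bounded integrands. Section 2 sets up a calculus for Taylor polynomials, and Section 3 constructs the coordinates. We prove (A) in Section 4, and (B) and (C) in Section 5. Section 6 draws the consequences for o-minimality.

\vspace{0.2cm}\hrule
{\footnotesize{\itshape 2020 Mathematics Subject Classification:} 03C64, 26E10, 28A75, 32B20\\
{\itshape Keywords and phrases:} o-minimal structure, parameterized integral, volume, quasianalytic class}

\section*{Notations}

Standard facts on o-minimal structures are taken from [5]. Unless another structure is named, ``definable'' means definable with real parameters in $\Rae$. The letters $C$ and $c$ in estimates denote positive constants which may change from line to line.

We fix a sufficiently saturated elementary extension $\IU$ of $\Rae$. Definable closure in $\IU$, always taken over $\IR$, is written $\dcl$. Let $\cO$ be the ring of bounded elements of $\IU$ and let $v$ be the associated valuation. We write $f\preceq g$, $f\prec g$ and $f\asymp g$ for $v(f)\geq v(g)$, $v(f)>v(g)$ and $v(f)=v(g)$, and $f\sim g$ for $f-g\prec g$. A {\bf unit} is an element $f\asymp1$. For a subfield $E$ we denote its value group by $v(E)$.

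\section{Preparations}

\subsection{The Denjoy class}

\hd{1.1 Definition}
A $C^\infty$-function $F$ on an open set $U\subset\IR^q$ is {\bf of class $\D$} if for every compact $Q\subset U$ there is $C$ such that
\[|\partial^\alpha F|\leq(Ck\log k)^k\quad\mbox{on $Q$ whenever }k=|\alpha|\geq2.\]
Let $\IR_\D$ be the expansion of the real field by the restrictions of all such functions to compact boxes.

\hd{1.2 Fact {\rm(Denjoy [4]; Rolin, Speissegger and Wilkie [22])}}
{\it The class $\D$ contains the analytic functions and is closed under sums, products and composition. A function of class $\D$ on a connected open set is zero if its Taylor series at one point is zero. The structure $\IR_\D$ is o-minimal and polynomially bounded.}

It is enough to estimate pure derivatives, by the following standard argument.

\hd{1.3 Lemma}
{\it Let $F$ be $C^\infty$ near a compact box $Q\subset\IR^q$, and suppose that $|\partial_i^kF|\leq(Ck\log k)^k$ on $Q$ for all $i$ and all $k\geq2$. Then $F$ is of class $\D$ on the interior of $Q$.}
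\pf
Let $Q'$ be a compact box in the interior, and let $m=k+q+1$. By [14, Theorem 1.4.2] there is a smooth $\chi$, supported in $Q$ and equal to $1$ near $Q'$, with $|\partial_i^j\chi|\leq(Cm)^j$ for $j\leq m$. The Leibniz rule gives $|\partial_i^m(\chi F)|\leq(Cm\log m)^m$. So the Fourier transform of $\chi F$ is bounded by $(Cm\log m)^m(1+|\xi|)^{-m}$. By Fourier inversion the derivatives of order $k$ of $F$ are bounded on $Q'$ by $(Cm\log m)^m$, hence by $(Ck\log k)^k$ with a larger $C$.
\eop

\subsection{The structures $\IR_\an$ and $\Rae$}

An {\bf an-field} is a subfield of $\IU$ which contains $\IR$ and is closed under all globally subanalytic functions. It contains the exponentials of its bounded elements and the logarithms of its positive units. By $E\langle z\rangle$ we denote the an-field generated by $E$ and $z$.

\hd{1.4 Fact {\rm([7, 9])}}
{\it The structure $\Rae$ is o-minimal and has analytic cell decomposition. Every definable function is piecewise given by terms built from the field operations, restricted analytic functions, $\exp$ and $\log$. In particular, an an-field closed under $\exp$ and $\log$ is definably closed.}

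We state the subanalytic preparation theorem at a point of $\IU$.

\hd{1.5 Fact {\rm(Lion and Rolin [19]; see also [2])}}
{\it Let $E$ be an an-field and let $z\notin E$. Every element of $E\langle z\rangle$ has the form
\[c\,|z-\theta|^\rho\;\Phi\big(a,\,b_1|z-\theta|^{1/d},\,b_2|z-\theta|^{-1/d}\big)\]
with $c,\theta,b_1,b_2\in E$, $a\in E^m$, $\rho\in\IQ$ and $d\in\IN$. Here the arguments of $\Phi$ are bounded, and $\Phi$ is real analytic and non-zero near their standard part.}

This has two consequences for value groups. If $v(z-\theta)\in v(E)$ for all $\theta\in E$, then $v(E\langle z\rangle)=v(E)$. If $v(z)\notin v(E)$, then $v(E\langle z\rangle)=v(E)+\IQ v(z)$. So in all cases $v(E\langle z\rangle)/v(E)$ has dimension at most one over $\IQ$.

\subsection{Reduction to bounded integrands}

Let $M=\dcl(a)$ for a finite tuple $a$, let $y\notin M$, and let $K=\dcl(a,y)$. Differentiating definable functions with respect to $y$ gives a derivation $f\mapsto f'$ of $K$ with kernel $M$. The next lemma adapts Rosenlicht's asymptotic integration in Hardy fields of finite rank [23].

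\hd{1.6 Lemma}
{\it For every non-zero $f\in K$ there is $u\in K$ with $u'\sim f$.}
\pf
Let $L=M+(K\cap\cO)$. For $g,h\in K$ we have
\[h\in L\mbox{ and }g'\preceq h'\quad\Longrightarrow\quad g\in L.\tag{1}\]
Indeed, there is an interval containing $y$, with endpoints in $M\cup\{\pm\infty\}$, on which $h$ is monotone with bounded oscillation and $|g'|\leq C|h'|$. For $y_0\in M$ in this interval, $|g(y)-g(y_0)|\leq C|h(y)-h(y_0)|$ is bounded.

Assume that the lemma fails for $f$. Then $\log|f/u'|\notin L$ for all $u\in K\setminus M$, since otherwise $f\sim cu'$ with $c\in M$. So we can define
\[\ell_0=y,\qquad u_j=f/\ell_j',\qquad\ell_{j+1}=\log|u_j|\notin L,\qquad r_j=\ell_j'/\ell_{j+1}'.\]
We have $f/u_j'=r_j$, so no $r_j$ is a unit. Also $u_{j+1}=r_ju_j$. Suppose that $r_j\prec1$ for some $j\geq1$. Then $r_j'\prec\ell_j'$ by (1), so $\ell_{j+2}'-\ell_{j+1}'=r_j'/r_j\prec\ell_{j+1}'$. This makes $r_{j+1}$ a unit, which is impossible. Hence $\ell_1'\succ\ell_2'\succ\cdots$. By (1), no non-trivial rational combination of $\ell_1,\ell_2,\ldots$ lies in $L$. So the $v(u_j)$ are linearly independent over $v(M)$.

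Now write $f$ as a term in $y$ over $M$, and let $E$ be the an-field generated over $M$ by $y$ and the values of the subterms. By the chain rule $E$ is closed under the derivation. It therefore contains $u_0=f$ and all $u_{j+1}=fu_j/u_j'$. But $v(E)/v(M)$ has finite dimension, a contradiction.
\eop

\hd{1.7 Proposition}
{\it Let $U\subset\IR^q$ and $f:U\times\IR^n\to\IR$ be definable, with $f(t,\cdot)$ integrable for all $t\in U$. Then there are definable functions $g_0$ and $h$ with $|h|\leq1$ such that
\[\int_{\IR^n}f(t,x)\,dx=g_0(t)\int_{]0,1[^n}h(t,s)\,ds\quad\mbox{for all }t\in U.\]}
\pf
Let first $g:\IR^{m+1}\to\IR_{\geq0}$ be definable. By Lemma 1.6, every point $(a,y)\in\IU^{m+1}$ lies on the graph of a definable function of $a$, or in a set $\{g\leq\partial_yu\leq2g\}$ with $u$ definable. By saturation finitely many of these sets suffice. Patching gives a definable $u$ such that each $u(a,\cdot)$ is $C^1$ and satisfies these inequalities outside a finite set, which is definable uniformly in $a$. Let $\tilde g=g$ on these finite sets and $\tilde g=\partial_yu$ elsewhere. Then $P(a,y)=\int_{-\infty}^y\tilde g(a,s)\,ds\in[0,\infty]$ is definable, being a sum of boundedly many increments of $u$.

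Put $g^*(a)=P(a,\infty)$ if this is finite and $g^*(a)=0$ otherwise. If $g^*(a)>0$, let $\varphi(a,s)$ be the least $y$ with $P(a,y)=sg^*(a)$. If $g(a,\cdot)$ is integrable, then for every Borel function $\psi$ with $|\psi|\leq g(a,\cdot)$ we have
\[\int_\IR\psi(y)\,dy=g^*(a)\int_0^1\frac{\psi(\varphi(a,s))}{\tilde g(a,\varphi(a,s))}\,ds.\]
Undefined quotients are read as $0$. The new integrand is bounded by $1$, and $g^*\leq2\int g\,dy$.

Apply this to $g_n=|f|$ in the variable $x_n$, then to $g_{n-1}=g_n^*$ in the variable $x_{n-1}$, and so on. For each $t\in U$ the function $g_j$ is integrable in $x_1,\ldots,x_j$ and dominates the integrand obtained so far. The assertion follows by Fubini's theorem.
\eop

\section{Control of Taylor polynomials}

In Sections 2--4 we work on open sets $W\subset\;]2,\infty[\,\times\IR^n$, and the first coordinate is called $N$. It is never differentiated. Accordingly, a function on $W$ is called smooth if it is $C^\infty$ for each fixed $N$.

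A {\bf test} at $p\in W$ is a pair $(\gamma,k)$, where $k\geq1$ is an integer and $\gamma$ is a germ of a $C^\infty$-curve with $\gamma(0)=p$ along which $N$ is constant. Given a test, a power series $\sum f_jT^j$ and $r>0$, we put
\[\Big\|\sum f_jT^j\Big\|_r=\sum_{j=1}^k|f_j|r^j.\]
The constant term is not counted. For a smooth function $f$, we write $\|f\|_r$ for this quantity applied to the Taylor series of $f\circ\gamma$. The quotient $\|f\|_r/r$ increases with $r$, and $\|f\|_{\rho r}\leq\rho^k\|f\|_r$ for $\rho\geq1$. Moreover,
\[\|fg\|_r\leq|f(p)|\,\|g\|_r+|g(p)|\,\|f\|_r+\|f\|_r\|g\|_r,\qquad\|e^f\|_r\leq e^{f(p)}\big(e^{\|f\|_r}-1\big).\tag{2}\]

\hd{2.1 Definition}
\begin{itemize}
\item[(a)] Let $A\geq1$. A smooth function $f$ is {\bf $A$-regular} for a test at $p$ if, with $\sigma=(2+|f(p)|)^A$,
\[\|f\|_r\leq\sigma r\quad\mbox{for all }r\leq\min\Big(\frac1{AN},\frac1\sigma\Big).\]
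\item[(b)] A finite set $S$ of smooth functions {\bf controls} $f$ on $W$ if for every $A$ there is $B$ with the following property: for every test at a point of $W$ with $k\leq Ae^N$ for which all members of $S$ are $A$-regular, $f$ is $B$-regular.
\end{itemize}

Regularity is preserved when $A$ increases, so control is transitive. It also passes to open subsets. If $f$ is bounded on $W$, the conclusion in (b) can equivalently be written as
\[\|f\|_r\leq Br\quad\mbox{for all }r\leq\frac1{BN}.\tag{3}\]

The next lemma is the source of the factor $\log k$. If $\sum g_jT^j$ is the Taylor series of $g\circ\gamma$, put $\bar g=\sum_{j=1}^k|g_j|T^j$ and
\[\mu_r(g)=e^{-g(p)}\,\|e^{\bar g}\|_r.\]
Then $\|e^{-g}\|_r\leq\mu_r(g)\leq e^{-g(p)}(e^{\|g\|_r}-1)$.

\hd{2.2 Lemma}
{\it For every $A$ there is $B$ with the following property. Let $g\geq0$ be $A$-regular for a test at $p$ with $k\leq Ae^N$. Assume that $g(p)\leq2\log N$, or that $g(p)\geq e^{2N}$, or that $N^{-1}\log(2+g)$ is $A$-regular. Then $\mu_r(g)\leq Br$ for all $r\leq1/(BN)$.}
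\pf
Constants depend only on $A$. Since $\mu_r(g)/r$ increases with $r$, it suffices to find one $r\geq1/(CN)$ with $\mu_r(g)\leq Cr$. Let $g_0=g(p)$, $\sigma=(2+g_0)^A$ and $r_0=\min(1/(AN),1/\sigma)$. Then $\|g\|_{r_0}\leq\sigma r_0\leq1$, so
\[\mu_{r_0}(g)\leq2\sigma e^{-g_0}r_0\leq Cr_0.\]

{\it Case 1: $g_0\leq2\log N$.} Then $\sigma\leq CN$, and we take $r=r_0$.

{\it Case 2: $g_0\geq e^{2N}$.} Take $r=1/(AN)$, so that $r_0\leq r\leq\sigma r_0$. Then $\mu_r(g)\leq2\sigma^{k+1}e^{-g_0}r$. The factor $\sigma^{k+1}e^{-g_0}$ is bounded because $k\leq A\sqrt{g_0}$.

{\it Case 3: $2\log N<g_0<e^{2N}$.} Now $u=N^{-1}\log(2+g)$ is $A$-regular and $0<u(p)\leq3$. For $r=1/(3\cdot5^AN)$ we get $\|Nu\|_r\leq1/3$. By (2), $\|g\|_r=\|e^{Nu}\|_r\leq1+g_0/2$. Hence $\mu_r(g)\leq e^{1-g_0/2}\leq e/N\leq Cr$.
\eop

\hd{2.3 Proposition}
{\it The following holds for smooth functions on $W$.
\begin{itemize}
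\item[(1)] If $(f_1,\ldots,f_m)$ takes values in a compact set near which $\Phi$ is analytic, then $\{f_1,\ldots,f_m\}$ controls $\Phi(f_1,\ldots,f_m)$.
\item[(2)] If $h$ is $f+g$ or $fg$, and $|f|+|g|\leq C(1+|h|)$ on $W$, then $\{f,g\}$ controls $h$.
\item[(3)] If $g\geq0$, then $\{g\}$ controls $e^g$.
\item[(4)] If $g\geq0$, then $\{g,\,N^{-1}\log(2+g)\}$ controls $e^{-g}$. The second function can be omitted if $g\leq2\log N$ on $W$ or $g\geq e^{2N}$ on $W$.
\end{itemize}}
\pf
(1): The Taylor series of $\Phi$ at the points of the compact set have a common majorant $C/(1-C\sum X_i)$. So $\|\Phi(f)\|_r\leq2C^2\sum\|f_i\|_r$ as soon as $\sum\|f_i\|_r\leq1/(2C)$. Now use inequality (3).

(2): Given $A$, both $(2+|f|)^A$ and $(2+|g|)^A$ are bounded by a fixed power $\sigma$ of $2+|h|$. For $r\leq\min(1/(AN),1/\sigma)$ we have $\|f\|_r,\|g\|_r\leq\sigma r\leq1$. Hence $\|h\|_r\leq2(1+|f(p)|+|g(p)|)\sigma r$, and the coefficient of $r$ is again bounded by a fixed power of $2+|h(p)|$.

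(3): With $\sigma=(2+g(p))^A$ and $r\leq\min(1/(AN),1/\sigma)$ we have $\|e^g\|_r\leq2e^{g(p)}\sigma r$. So $e^g$ is $(A+2)$-regular.

(4): This follows from Lemma 2.2.
\eop

\section{Construction of adapted coordinates}

Let $\Omega_n=\;]2,\infty[\,\times\,]0,1[^n$. Fix a point $p=(N,x,y)$ of $\Omega_{n+1}(\IU)$ which is {\bf generic}, that is, which lies in no nowhere dense definable set. Here $y$ is the last coordinate. Put
\[M=\dcl(N,x),\qquad K=\dcl(N,x,y),\]
and write $f'$ for $\partial f/\partial y$. By a neighbourhood of $p$ we mean a definable open subset of $\Omega_{n+1}$ whose extension to $\IU$ contains $p$. By genericity, a definable condition which holds at $p$ holds on a neighbourhood of $p$. So the elements of $K$ can be identified with germs of definable analytic functions on such neighbourhoods. The elements of $M$ are the germs which do not depend on $y$.

\subsection{Stable sets}

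For $\lambda\in K$, let $G_\lambda$ be the set of all $f\in K$ which are controlled, on some neighbourhood of $p$, by $\lambda$ together with finitely many elements of $M$. By transitivity, $\kappa\in G_\lambda$ implies $G_\kappa\subset G_\lambda$.

\hd{3.1 Definition}
A set $G$ with $M\subset G\subset K$ is {\bf stable} if it satisfies the following.
\begin{itemize}
\item[(S1)] If $f\in(G\cap\cO)^m$ and $\Phi$ is analytic near the standard part of $f$, then $\Phi(f)\in G$.
\item[(S2)] If $f,g\in G$, $h\in\{f+g,fg\}$ and $|f|+|g|\preceq1+|h|$, then $h\in G$.
\item[(S3)] If $0\leq g\in G$, then $e^g\in G$.
\item[(S4)] If $0\leq g\in G$, and if $g\leq2\log N$ or $g\geq e^{2N}$ or $N^{-1}\log(2+g)\in G$, then $e^{-g}\in G$.
\end{itemize}

By Proposition 2.3 every $G_\lambda$ is stable, and so is the union of a chain of stable sets. By (S2), a stable set is closed under multiplication by its units and under sums of elements with distinct valuations.

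\hd{3.2 Lemma}
{\it Let $G$ be stable, let $E\subset G$ be an an-field, and let $z\in K\setminus E$. If $c|z-\theta|^\rho\in G$ for all $c,\theta\in E$ and $\rho\in\IQ$, then $E\langle z\rangle\subset G$. If $v(z)\notin v(E)$, it suffices to assume this for $\theta=0$.}
\pf
The first assertion follows from Fact 1.5, (S1) and (S2). If $v(z)\notin v(E)$, then $z-\theta$ equals $z(1-\varepsilon)$ or $-\theta(1-\varepsilon)$, where $\varepsilon=\theta/z$, respectively $\varepsilon=z/\theta$, is infinitesimal. By assumption $\varepsilon\in G$, so $(1-\varepsilon)^\rho$ is a unit in $G$. This gives the second assertion.
\eop

\hd{3.3 Lemma}
{\it Let $G$ be stable. Assume that $G$ contains an an-field $E\supsetneq M$ which is closed under $\log$. Then $G=K$.}
\pf
By Zorn's lemma we may take $E$ maximal. Let $g\in E$ and $z=e^g$, and suppose that $v(z)\notin v(E)$. For $0<c\in E$ and $\rho\in\IQ$ we have $cz^\rho=e^h$ with $h=\log c+\rho g\in E$. Since also $N^{-1}\log(2+|h|)\in E$, we get $cz^\rho\in G$ from (S3) or (S4). By Lemma 3.2, $E\langle z\rangle\subset G$. Every positive element of $E\langle z\rangle$ is the product of some $cz^\rho$ and a positive unit, so this field is closed under $\log$. This contradicts maximality.

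Hence $z\asymp c$ for some $0<c\in E$. Then $g-\log c$ is bounded, and $z=c\,e^{g-\log c}\in E$. So $E$ is closed under $\exp$, and it is definably closed by Fact 1.4. The exchange property gives $E=K$.
\eop

\subsection{Existence of the coordinate}

\hd{3.4 Proposition}
{\it For every finite $S\subset K$ there is a positive $\lambda\in K\setminus M$ such that $S\subset G_\lambda$ and $e^\lambda/\lambda'\in G_\lambda\cap\cO$.}
\pf
Put $z_0=y$. Given $z_i$, choose if possible $\theta_i\in M$ with $v(z_i-\theta_i)\notin v(M)$, and put
\[y_i=|z_i-\theta_i|,\qquad z_{i+1}=\log y_i.\]
The terms of $z_i=\theta_i\pm y_i$ have distinct valuations, so $\theta_i,y_i\preceq z_i$. In particular $y_0$ is bounded and not a unit, hence infinitesimal. For $i\geq1$ we have $y_i\succ1$, since otherwise $y_{i-1}\asymp e^{\theta_i}$. So $y_1\succ y_2\succ\cdots$, and all $y_i$ and $z_i$ with $i\geq1$ are $\preceq\log y_0$. We note two consequences:
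\[1/z_i'=\pm y_0\cdots y_{i-1},\qquad\mbox{and}\qquad y_0P\prec1\mbox{ for every product $P$ of $y_i,z_i$ with $i\geq1$}.\tag{4}\]

{\bf Case 1:} The process stops at $z=z_j$, so that $v(z-\theta)\in v(M)$ for all $\theta\in M$.

Consider all positive units of the form $\lambda=(z-\theta)/c$ with $\theta,c\in M$. There is one for every $\theta$. Let $\lambda_1,\lambda_2$ be two of them, with denominators $c_2\preceq c_1$. Then $\lambda_1=a+(c_2/c_1)\lambda_2$ with $a\in M\cap\cO$, so $G_{\lambda_1}\subset G_{\lambda_2}$. Hence these sets $G_\lambda$ form a chain, and their union $G$ is stable. It contains all elements $b|z-\theta|^\rho=b|c|^\rho\lambda^\rho$ with $b\in M$. By Lemma 3.2 it contains $M\langle z\rangle$. This field has the value group of $M$ and is therefore closed under $\log$. By Lemma 3.3, $G=K$.

Choose $\lambda_1=z/c_1$ with $\theta=0$. Then $c_1\asymp z$, so $1/\lambda_1'=c_1/z'$ is bounded by (4). Now choose $\lambda$ with denominator $c\preceq c_1$ such that $G_\lambda$ contains $S$ and $1/\lambda_1'$. Then $e^\lambda/\lambda'=e^\lambda\cdot(c/c_1)\cdot(1/\lambda_1')$ is a product of bounded elements of $G_\lambda$.

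{\bf Case 2:} The process does not stop.

For $i\geq1$ we have $y_i=\exp(\theta_{i+1}\pm y_{i+1})\in G_{y_{i+1}}$ by (S2) and (S3). So $G_{y_1}\subset G_{y_2}\subset\cdots$, and the union $G$ is stable. Let
\[V_j=M+\IQ y_1+\cdots+\IQ y_j,\qquad V=\bigcup_jV_j.\]
The non-zero terms of such a sum have distinct valuations. Hence $V_j\subset G_{y_j}$, and the bounded elements of $V$ lie in $M$. Also $\log y_i\in V_{i+1}$ for all $i\geq0$.

{\it Claim:} $e^{-g}\in G$ for all $g\in V$.

{\it Proof of the claim:} By (S3) and (S4) this holds if $g\leq2\log N$ or $g\geq e^{2N}$. Let $\beta\geq2\log N$. We show that if the claim holds for all $g\leq\beta$, then it holds for all $g\leq e^\beta$. Two such steps finish the proof, because $e^{N^2}\geq e^{2N}$.

So let $g\leq e^\beta$. We may assume that $0<g<e^{2N}$ and $g\notin M$. Up to a bounded element of $M$ we can write $g$ as $g_0+\cdots+g_s$, where $g_0\succ\cdots\succ g_s\succ1$ and each $g_l$ lies in $M$ or in some $\IQ y_i$. Put $\tilde g=g_0+\cdots+g_s-2$. Then $e^{-g}$ and $e^{-\tilde g}$ differ by a factor which is a unit of $M$. By (S4) it suffices to show that both summands on the right of
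\[\frac{\log(2+\tilde g)}N=\frac{\log g_0}N+\frac1N\log\Big(1+\sum_{l\geq1}\frac{g_l}{g_0}\Big)\]
are bounded elements of $G$. For $l\geq1$ we have $|g_l/g_0|=e^{-h}$ with $h\in V$ and $h\leq\log g\leq\beta$. So these infinitesimals lie in $G$, and (S1) settles the second summand. The first summand is bounded because $g<e^{2N}$. It lies in $M$ if $g_0\in M$. Otherwise $g_0=\rho y_i$, and the summand equals
\[(\log\rho+\theta_{i+1})/N\pm y_{i+1}/N.\]
Both terms are bounded, and the first lies in $M$. The second is $\pm e^{-h}$ with $h=\log N-\log y_{i+1}\in V$ and $h\leq\log N$, so it lies in $G$.
\eoc

By the claim, $G$ contains all monomials $c\,y_0^{\rho_0}\cdots y_j^{\rho_j}$ with $c\in M$ and $\rho_i\in\IQ$. Taking logarithms, we see that such a monomial is a unit only if all $\rho_i$ vanish. So the $v(y_i)$ are linearly independent over $v(M)$. By Fact 1.5, Lemma 3.2 and induction on $j$, every element of $E_j=M\langle y_0,\ldots,y_j\rangle$ is a monomial times a unit of $E_j$, and $E_j\subset G$. The union of the $E_j$ is closed under $\log$. By Lemma 3.3, $G=K$.

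It remains to choose $\lambda$. There is $j\geq1$ with $\log y_j\succ e^{2N}$ or $\log y_j\prec\log N$. Indeed, if $y_3\geq e^{2N}$, then $\log y_1\succeq y_2\succ e^{2N}$. If $y_3<e^{2N}$, then $y_4\preceq N$ and $\log y_5\prec y_5\preceq\log N$. Fix such a $j$. The element $w=y_0\cdots y_{j-1}y_j^2$ is bounded by (4). Take $\lambda=y_J$ with $J\geq j+2$ so large that $G_\lambda$ contains $S$ and $w$. Then
\[e^\lambda/\lambda'=\pm w\,e^{-g},\qquad g=\log y_j-\log y_{j+1}-\cdots-\log y_{J-1}-y_J.\]
Here $g\in V_J\subset G_\lambda$ and $g\sim\log y_j$. By the choice of $j$ and (S4), $e^{-g}$ is a bounded element of $G_\lambda$.
\eop

\hd{3.5 Corollary}
{\it Let $W\subset\Omega_{n+1}$ be definable, open and dense, and let $S$ be a finite set of definable analytic functions on $W$. There is a cell decomposition of $\Omega_{n+1}$ such that every open cell $X$ lies in $W$ and admits the following data:
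\begin{itemize}
\item[(a)] a definable analytic function $\lambda>0$ on $X$ such that $\lambda'$ has no zero and $e^\lambda/\lambda'$ is bounded;
\item[(b)] a finite set $S_0$ of definable analytic functions on the base of $X$ such that $S_0\cup\{\lambda\}$ controls $e^\lambda/\lambda'$ and all members of $S$ on $X$.
\end{itemize}}
\pf
By Proposition 3.4 every generic point has a neighbourhood in $W$ with such data. By saturation, finitely many of these neighbourhoods cover $\Omega_{n+1}$ up to a nowhere dense definable set. Take a cell decomposition compatible with them.
\eop

\section{Regularity of parameterized integrals}

\hd{4.1 Definition}
A bounded Borel function $F:\Omega_n\to\IR$ is {\bf controlled} if there is a dense open definable set $W\subset\Omega_n$ on which $F$ is smooth and is controlled by finitely many definable analytic functions.

The function $F$ need not be definable. A bounded definable function is controlled, namely by itself.

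\hd{4.2 Proposition}
{\it If $F$ is controlled on $\Omega_{n+1}$, then $\int_0^1F(N,x,y)\,dy$ is controlled on $\Omega_n$.}
\pf
Apply Corollary 3.5 to the data controlling $F$. It suffices to treat the contribution of one open cell $X$ over its base $Y$. The function $\lambda$ maps the fibres of $X$ onto intervals $]a,b[$ with $0\leq a<b\leq\infty$. After subdividing $Y$, we may assume that $a$ is analytic and that $b$ is analytic or identically $\infty$. In the latter case all terms involving $b$ below are to be omitted. In the coordinates $(N,x,\lambda)$ the contribution of $X$ is
\[I=\int_a^bH\,e^{-\lambda}\,d\lambda,\qquad H=F\,e^\lambda/|\lambda'|.\]
The function $H$ is bounded, and it is controlled by $S_0\cup\{\lambda\}$. We show that $I$ is smooth and is controlled on $Y$ by
\[S_1=S_0\cup\big\{a,\ b,\ N^{-1}\log(2+a),\ N^{-1}\log(2+b)\big\}.\]
For small $\varepsilon\in\;]0,1[$, let $I_\varepsilon$ be the integral from $a+\varepsilon$ to $b-\varepsilon$, or to $1/\varepsilon$ if $b=\infty$.

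{\it Claim:} For every $A$ there is $B$ with the following property. Let $(\gamma,k)$ be a test at $p\in Y$ with $k\leq Ae^N$ for which the members of $S_1$ are $A$-regular. Then $\|I_\varepsilon\|_r\leq Br$ for $r\leq1/(BN)$, whenever the lower limit of $I_\varepsilon$ at $p$ is less than the upper one.

{\it Proof of the claim:} Let $\alpha<\beta$ be these limits at $p$, and let $\Delta(T)=a(\gamma(T))-a(p)$. For small $T$ we have
\[I_\varepsilon(\gamma(T))=\int_\alpha^\beta H(\gamma(T),\lambda)e^{-\lambda}\,d\lambda-R_a(T)+R_b(T),\]
where
\[R_a(T)=\int_0^1H\big(\gamma(T),\alpha+s\Delta(T)\big)\,\Delta(T)\,e^{-\alpha-s\Delta(T)}\,ds\]
and $R_b$ is defined in the same way from $b$ and $\beta$. Each curve along which $H$ is evaluated here defines a test at a point of $X$. For this test the members of $S_0$ are $A$-regular. The coordinate $\lambda$ is $2A$-regular, because $\alpha\geq a(p)$ and $(2+\beta)^2\geq2+b(p)$. So along all these curves $\|H\|_r\leq B_1r$ for $r\leq1/(B_1N)$, where $B_1$ depends only on $A$.

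For such $r$, the first integral has norm at most $B_1r$. The series $\Delta e^{-s\Delta}$ has no constant term and is majorized by $\bar a\,e^{s\bar a}$, and $\int_0^1\bar a\,e^{s\bar a}\,ds=e^{\bar a}-1$. Therefore
\[\|R_a\|_r\leq(1+\sup|H|)\,\mu_r(a),\qquad\|R_b\|_r\leq e\,(1+\sup|H|)\,\mu_r(b).\]
The claim follows from Lemma 2.2.
\eoc

Now fix $N$, $k$ and a compact ball in the fibre of $Y$ over $N$. All straight lines of unit speed through points of the ball satisfy the hypothesis of the claim with one value of $A$. So the derivatives of $I_\varepsilon$ of any given order are bounded on the ball, uniformly in small $\varepsilon$. Since $I_\varepsilon\to I$ uniformly, the Arzel\`a--Ascoli theorem shows that $I$ is smooth and that all derivatives converge. Hence the estimate of the claim holds for $I$.
\eop

\hd{4.3 Proposition}
{\it Let $F:\;]0,1[^q\to\IR$ be controlled when viewed as a function on $\Omega_q$ which does not depend on $N$. Then $F$ is of class $\D$ on a dense open definable set.}
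\pf
The function $F$ is $C^\infty$ on a dense open definable set. By Lemma 1.3 and symmetry, it suffices to estimate the derivatives with respect to the last variable $y=t_q$. Apply Corollary 3.5 to the functions controlling $F$ together with $y$. On each open cell put $w=e^{-\lambda}$.

{\it Claim:} Every point of some dense open definable subset of $]0,1[^q$ lies in an open box $Q$ for which there is $N_0$ such that $[N_0,\infty[\,\times Q$ is contained in one open cell and $\lambda'$ is bounded there.

{\it Proof of the claim:} For $t$ outside a nowhere dense definable set, $(N,t)$ lies in one open cell for all large $N$. The threshold can be chosen as a definable function of $t$, so it is locally bounded on a dense open definable set. The function $w$ is monotone in $y$ with values in $]0,1[$. Hence $\int|w'|\,dy\leq1$ along every vertical segment in the cell. By Fatou's lemma, the definable set of all $t$ with $\lim_{N\to\infty}|w'(N,t)|=\infty$ has empty interior. For the other $t$ we can choose definably a bound for $|w'(N,t)|$ valid for large $N$. This bound and its threshold are again locally bounded on a dense open definable set.

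So we find $Q$ and $N_0$ such that $w'$ is bounded on $[N_0,\infty[\,\times Q$. By Corollary 3.5(a), $|w'|\geq c>0$. As $w$ is positive, it is bounded away from $0$ after we shrink $Q$. Then $\lambda'=-w'/w$ is bounded.
\eoc

Let $t\in Q$, let $k\geq e^{N_0}$, and put $N=\log k$. Consider the test of order $k$ at $(N,t)$ in which $\lambda$ moves with unit speed while $N,t_1,\ldots,t_{q-1}$ are fixed. The members of $S_0$ are constant along it, and $\lambda$ is $1$-regular. So there is $B$, independent of $t$ and $k$, with
\[\|F\|_r\leq Br,\qquad\|y\|_r\leq Br,\qquad\mbox{where }r=\frac1{BN}.\]
Let $P_F$ and $P_y$ be the Taylor polynomials of degree $k$ of $F$ and $y$ along the test, without constant terms. For complex $|T|\leq r$ we have $|P_F(T)|\leq1$ and $|P_y(T)-P_y'(0)T|\leq B|T|^2/r$. By the claim, $|P_y'(0)|\geq\delta$ for a constant $\delta>0$. Apply Rouch\'e's theorem on the circle $|T|=\delta r/(2B)$. It shows that $P_y$ has a holomorphic inverse on the disc of radius $\delta^2r/(4B)$, with values inside that circle. The derivatives of order $1,\ldots,k$ of $P_F\circ P_y^{-1}$ at $0$ are those of $F$ with respect to $y$ at $t$. Cauchy's inequality gives
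\[|\partial_y^kF(t)|\leq k!\,\big(4B^2\delta^{-2}\log k\big)^k.\]
This is the required estimate for all large $k$. The finitely many remaining orders are bounded on compact subsets of $Q$.
\eop

\hd{4.4 Theorem}
{\it Let $U\subset\IR^q$ be open and definable, and let $f:U\times\IR^n\to\IR$ be definable with $f(t,\cdot)$ integrable for all $t\in U$. Then there is a closed definable set $Z$ with $\dim Z<q$ such that
\[F(t)=\int_{\IR^n}f(t,x)\,dx\]
is of class $\D$ on $U\setminus Z$.}
\pf
After a semialgebraic analytic change of the parameters, we may assume that $U\subset\;]0,1[^q$. Write $F=g_0\int h\,ds$ as in Proposition 1.7, and extend $h$ by zero to $]0,1[^{q+n}$. The function $g_0$ is analytic on a dense open definable subset of $U$. The function $h$ is controlled on $\Omega_{q+n}$. Applying Proposition 4.2 $n$ times and then Proposition 4.3, we see that $\int h\,ds$ is of class $\D$ on a dense open definable set.
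\eop

Taking characteristic functions, we obtain the same statement for the volumes of a definable family.

\section{Sharpness}

\subsection{Functions of class $\D$ as integrals}

We use the following representation of the one-sided stable laws.

\hd{5.1 Fact {\rm(Kanter [18])}}
{\it For $0<\tau<1$ and $\omega\in\;]0,1[^2$ let
\[X(\tau,\omega)=\Big(\frac{a_\tau(\pi\omega_1)}{-\log\omega_2}\Big)^{(1-\tau)/\tau},\qquad a_\tau(\theta)=\frac{(\sin\tau\theta)^{\tau/(1-\tau)}\,\sin((1-\tau)\theta)}{(\sin\theta)^{1/(1-\tau)}}.\]
Then $\int_{]0,1[^2}\exp(-xX(\tau,\omega))\,d\omega=\exp(-x^\tau)$ for all $x\geq0$.}

For $0<u<1$ put $z(\tau,u,\omega)=\exp\big(-|\log u|^{1/\tau}X(\tau,\omega)\big)$. This function is definable and takes values in $]0,1[$. By Fact 5.1, $\int z^m\,d\omega=u^{m^\tau}$. Hence
\[\int_{]0,1[^3}u^{s-1}\,z(\tau,u,\omega)^m\,du\,d\omega=\frac1{s+m^\tau}\qquad(m\in\IN,\ s\geq1).\tag{5}\]
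As a function of $\tau$, the right side has poles at distance $\pi/\log m$ from the real axis. We use it as a Cauchy kernel.

\hd{5.2 Theorem}
{\it Let $F$ be of class $\D$ near a compact box $Q\subset\IR^q$. Then there is a bounded definable function $h$ such that $F(t)=\int_{]0,1[^{4q}}h(t,x)\,dx$ for all $t\in Q$. In particular, $F$ is on $Q$, up to an additive constant, the volume of a bounded definable family.}
\pf
By compactness it suffices to find $h$ near a given point $t^0$. For small $\delta>0$, the function $F(t^0+\delta(\sin\theta_1,\ldots,\sin\theta_q))$ is periodic and of class $\D$. Its Fourier coefficients satisfy $|a_\nu|\leq(Ck\log k/|\nu|)^k$ for $\nu\neq0$ and all $k\geq2$, where $|\nu|$ is the maximum norm. Choosing $k$ close to a small multiple of $|\nu|/\log|\nu|$, we get
\[|a_\nu|\leq C\exp\big(-c|\nu|/\log(2+|\nu|)\big).\]
With this $c$, substitute $\theta_j=\eta(\tau_j-\frac12)$, where $\eta=\min(1,c/(12\pi q))$. Near $t^0$ the $\tau_j$ are definable functions of $t$ with values in $[\frac13,\frac23]$. For $m\geq2$, let $\psi_m(\tau)$ be the sum of the Fourier terms with $(m-2)^3\leq|\nu|<(m-1)^3$. Let $\Sigma_m$ be the strip $|\im\tau|<2\pi/\log m$. On $\Sigma_m^q$ each of these terms is bounded by $C\exp(-c|\nu|/(6\log m))$. Hence
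\[F=\sum_{m\geq2}\psi_m,\qquad|\psi_m|\leq Ce^{-m^2}\mbox{ on }\Sigma_m^q.\tag{6}\]

Let $\phi$ be a holomorphic function of one variable on $\Sigma_m$ with $|\phi|\leq1$. Apply Cauchy's formula to $\phi(\log\zeta/\log m)$ on the annulus $1<|\zeta|<m$, slit along the negative axis, at the point $\zeta=m^\tau$. For $0<\tau<1$ we obtain
\[\phi(\tau)=\phi_0(\tau)+\sum_{l=1}^{m-1}\int_0^1\frac{\phi_l(\sigma)}{l+\sigma+m^\tau}\,d\sigma.\]
Here $\phi_0$ is the contribution of the two circles, and
\[\phi_l(\sigma)=\frac1{2\pi i}\Big[\phi\Big(\frac{\log(l+\sigma)-i\pi}{\log m}\Big)-\phi\Big(\frac{\log(l+\sigma)+i\pi}{\log m}\Big)\Big].\]
The function $\phi_0$ is holomorphic on $\frac14<\re\tau<\frac34$ and is bounded there by an absolute constant. For $l\geq1$, the function $\phi_l$ is holomorphic and bounded by $1$ on $\re\sigma>-1$. So
\[(\Lambda_m\phi)(\tau,\sigma,u,w,z)=\phi_0(\tau)+w\,z^m\sum_{l=1}^{m-1}\phi_l(\sigma)u^{l-1}\]
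is holomorphic and bounded by $C^m$ on the domain
\[\Pi=\big\{\tfrac14<\re\tau<\tfrac34,\ \re\sigma>-1,\ |u|,|w|,|z|<2\big\},\]
which does not depend on $m$. By (5), for real $\tau\in[\frac13,\frac23]$,
\[\phi(\tau)=\int_{]0,1[^4}(\Lambda_m\phi)\big(\tau,\sigma,u,u^\sigma,z(\tau,u,\omega)\big)\,d\sigma\,du\,d\omega.\]

Now apply the linear operator $\Lambda_m$ to $\psi_m$ in each of its $q$ variables, and sum over $m$. By (6), the sum converges uniformly on $\Pi^q$ to a holomorphic function $\Theta$. Let $h$ be the real part of $\Theta$ evaluated at
\[\big(\tau_j,\ \sigma_j,\ u_j,\ u_j^{\sigma_j},\ z(\tau_j,u_j,\omega_j)\big)_{1\leq j\leq q}.\]
These arguments are definable and stay in a compact set of real points of $\Pi^q$. So $h$ is bounded and definable, and its integral is $F$.
\eop

\subsection{A nowhere analytic area in $\IR_{\exp}$}

Restricted analytic functions are not needed to destroy analyticity.

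\hd{5.3 Theorem}
{\it The function
\[F(\tau,b,c)=\int_0^\infty\frac{e^{-x}}{1-c\,\exp(-bx^\tau)}\,dx\]
is real analytic at no point of $]0,1[^3$.}
\pf
For real $\tau,b\in\;]0,1[$ and complex $|c|<1$ we have $F=\sum_{m\geq0}\Psi(mb,\tau)c^m$ and $|F|\leq1/(1-|c|)$, where
\[\Psi(\zeta,\tau)=\int_0^\infty e^{-x-\zeta x^\tau}\,dx=\sum_{j\geq0}\frac{\Gamma(1+j\tau)}{j!}(-\zeta)^j.\]
The function $\Psi$ is holomorphic for $\zeta\in\mathbb C$ and $0<\re\tau<1$. By Stirling's formula $|\Gamma(1+j\tau)|^{1/j}\to\infty$. So for no such $\tau$ is $\Psi(\cdot,\tau)$ of exponential type.

Assume that $F$ is analytic at $(\tau_0,b_0,c_0)$.

{\it Claim 1:} For complex $\tau$ near $\tau_0$ and real $\zeta\geq0$ we have $|\Psi(\zeta,\tau)|\leq Ce^{C\zeta}$.

{\it Proof of Claim 1:} We use Bernstein's classical argument for separately analytic functions. Expand $F$ in Chebyshev polynomials in $\tau$ on a small interval around $\tau_0$. For real $b$ near $b_0$, the coefficients $a_j(b,c)$ are holomorphic in $|c|<1$ and bounded by $2/(1-|c|)$. By assumption there is $\eta>0$ with $|a_j|\leq Ce^{-\eta j}$ on a disc around $c_0$. The two-constants theorem gives a bound of the same form, with a smaller $\eta$, on $|c|\leq\frac12$. So $F$ extends to a bounded holomorphic function of $\tau$ near $\tau_0$ and $|c|<\frac12$, uniformly in $b$. Cauchy's inequality in $c$ yields $|\Psi(mb,\tau)|\leq C2^m$. The claim follows because the numbers $mb$ cover a half-line.
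\eoc

{\it Claim 2:} For $|\tau-\frac12|<\frac12$ and real $s\geq1$ we have $|\Psi(s^{1-\tau},\tau)|\leq Cs$, with $C$ depending on $\tau$.

{\it Proof of Claim 2:} For real $\tau$, rescale $x$ by $s$ and then substitute $u=x^\tau$ on $]0,1[$. This gives
\[\Psi(s^{1-\tau},\tau)=\frac s\tau\int_0^1e^{-s(u+u^{1/\tau})}u^{1/\tau-1}\,du+s\int_1^\infty e^{-s(x+x^\tau)}\,dx.\]
On the given disc we have $\re\tau<1$ and $\re(1/\tau)>1$. Both sides are holomorphic there, so the identity persists. The first integrand has modulus at most $1$. The second has modulus at most $\exp(-x+x^{\re\tau})$, which is integrable.
\eoc

Fix a non-real $\tau$ near $\tau_0$. The curve $s\mapsto s^{1-\tau}$, $s\geq1$, is a logarithmic spiral. It meets the positive axis at the points $\kappa^j$, $j\geq0$, for some $\kappa>1$. The turn from $\kappa^j$ to $\kappa^{j+1}$ and the segment joining these points form a Jordan curve around the disc $|\zeta|<\kappa^j$. By the two claims and the maximum principle, $|\Psi(\zeta,\tau)|\leq C\exp(C\kappa^{j+1})$ on this disc. So $\Psi(\cdot,\tau)$ is of exponential type, a contradiction.
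\eop

\section{Applications}

We return to the question of van den Dries. The structure $(\IR_\D,\exp)$ is o-minimal by Fact 1.2 and [24], and it expands $\Rae$.

\hd{6.1 Corollary}
{\it\begin{itemize}
\item[(1)] Let $F$, $U$ and $Z$ be as in Theorem 4.4. The restriction of $F$ to any compact box in $U\setminus Z$ is definable in $\IR_\D$. Hence the expansion of $\Rae$ by all these restrictions, for all $F$ simultaneously, is o-minimal.
\item[(2)] Every expansion of the real field which defines the volumes of all bounded families definable in $\Rae$ is an expansion of $(\IR_\D,\exp)$.
\end{itemize}}
\pf
Part (1) follows from Theorem 4.4. Part (2) follows from Theorem 5.2 and the fact that the part of the unit square where $xy<t$ has area $t-t\log t$ for $0<t<1$.
\eop

\hd{6.2 Corollary {\rm(Identity theorem)}}
{\it Let $Y\subset\IR^q$ and $f:Y\times\IR^n\to\IR$ be definable, and assume that $F(t)=\int f(t,x)\,dx$ converges absolutely for all $t\in Y$. Then $Y$ has a finite partition into definable analytic cells on each of which $F$ is of class $\D$. On each cell, $F$ is either identically zero or has no zero of infinite order. In particular, for $q=1$ the boundary of the zero set of $F$ has only finitely many accumulation points.}
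\pf
An analytic cell is identified with an open cell by a coordinate projection. Apply Theorem 4.4 in these coordinates and use induction on $\dim Y$. The remaining assertions follow from quasianalyticity.
\eop

\hd{6.3 Corollary}
{\it An o-minimal expansion of the real field with analytic cell decomposition does not define the areas of all families of plane sets definable in $\IR_{\exp}$, and it is not closed under parameterized integration.}
\pf
The function in Theorem 5.3 is the area of such a family, and it is analytic on no open set. A structure closed under integration defines $\log$, hence $\exp$, hence this function.
\eop

The Pfaffian closure preserves analytic cell decomposition [21]. So Corollary 6.3 applies to the Pfaffian closure of $\IR_\an$, and to those of the structures generated by convergent generalized power series [10] and by multisummable series [11]. It also bears on the non-archimedean measure of [16]. That construction evaluates real volume functions in a model of a theory in which they are definable. For sets defined with exponentiation, none of the structures just listed can play this role.

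\vspace{0.5cm}
{\footnotesize\centerline{\bf References}
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(1)] R. Cluckers, G. Comte, J.-P. Rolin and T. Servi: Mellin transforms of power-constructible functions. arXiv:2304.04538.
\item[(2)] R. Cluckers and D. Miller: Stability under integration of sums of products of real globally subanalytic functions and their logarithms. {\it Duke Math. J.} {\bf156} (2011), 311--348.
\item[(3)] G. Comte, J.-M. Lion and J.-P. Rolin: Nature log-analytique du volume des sous-analytiques. {\it Illinois J. Math.} {\bf44} (2000), 884--888.
\item[(4)] A. Denjoy: Sur les fonctions quasi-analytiques de variable r\'eelle. {\it C. R. Acad. Sci. Paris} {\bf173} (1921), 1329--1331.
\item[(5)] L. van den Dries: Tame Topology and O-minimal Structures. Cambridge University Press, 1998.
\item[(6)] L. van den Dries: Re: Measures of semi algebraic sets. FOM mailing list, 15 December 1997.
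\item[(7)] L. van den Dries, A. Macintyre and D. Marker: The elementary theory of restricted analytic fields with exponentiation. {\it Ann. of Math.} {\bf140} (1994), 183--205.
\item[(8)] L. van den Dries, A. Macintyre and D. Marker: Logarithmic-exponential power series. {\it J. London Math. Soc.} {\bf56} (1997), 417--434.
\item[(9)] L. van den Dries and C. Miller: On the real exponential field with restricted analytic functions. {\it Israel J. Math.} {\bf85} (1994), 19--56.
\item[(10)] L. van den Dries and P. Speissegger: The real field with convergent generalized power series. {\it Trans. Amer. Math. Soc.} {\bf350} (1998), 4377--4421.
\item[(11)] L. van den Dries and P. Speissegger: The field of reals with multisummable series and the exponential function. {\it Proc. London Math. Soc.} {\bf81} (2000), 513--565.
\item[(12)] J. \'Ecalle: Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac. Hermann, 1992.
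\item[(13)] P. Freni: Absorbed types and derivations in exponential o-minimal theories. arXiv:2511.13447.
\item[(14)] L. H\"ormander: The Analysis of Linear Partial Differential Operators I. Springer, 1983.
\item[(15)] T. Kaiser: First order tameness of measures. {\it Ann. Pure Appl. Logic} {\bf163} (2012), 1903--1927.
\item[(16)] T. Kaiser: Lebesgue measure and integration theory on non-archimedean real closed fields with archimedean value group. {\it Proc. London Math. Soc.} {\bf116} (2018), 209--247.
\item[(17)] T. Kaiser and J. Ruppert: Asymptotics of parameterized exponential integrals given by Brownian motion on globally subanalytic sets. arXiv:1710.07085.
\item[(18)] M. Kanter: Stable densities under change of scale and total variation inequalities. {\it Ann. Probab.} {\bf3} (1975), 697--707.
\item[(19)] J.-M. Lion and J.-P. Rolin: Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles. {\it Ann. Inst. Fourier} {\bf47} (1997), 859--884.
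\item[(20)] J.-M. Lion and J.-P. Rolin: Int\'egration des fonctions sous-analytiques et volumes des sous-ensembles sous-analytiques. {\it Ann. Inst. Fourier} {\bf48} (1998), 755--767.
\item[(21)] J.-M. Lion and P. Speissegger: Analytic stratification in the Pfaffian closure of an o-minimal structure. {\it Duke Math. J.} {\bf103} (2000), 215--231.
\item[(22)] J.-P. Rolin, P. Speissegger and A. J. Wilkie: Quasianalytic Denjoy--Carleman classes and o-minimality. {\it J. Amer. Math. Soc.} {\bf16} (2003), 751--777.
\item[(23)] M. Rosenlicht: The rank of a Hardy field. {\it Trans. Amer. Math. Soc.} {\bf280} (1983), 659--671.
\item[(24)] P. Speissegger: The Pfaffian closure of an o-minimal structure. {\it J. Reine Angew. Math.} {\bf508} (1999), 189--211.
\end{itemize}}

\end{document}
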